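\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lem}[theorem]{LEMMA}
\newtheorem{prop}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{rmk}[theorem]{REMARK}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}

\title[Perturbations of hyponormal operators]{Invariant subspaces for Hilbert--Schmidt perturbations of hyponormal operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the invariant subspace problem for perturbations $A+K$ of a hyponormal operator $A$. We show that, if $A$ is not normal, then $A+K$ has a nontrivial closed invariant subspace for every Hilbert--Schmidt operator $K$. The same holds if $A$ has a trace class self-commutator and a nonzero principal function. Together with the recently solved normal case, this settles the problem for all trace class perturbations of hyponormal operators. As in the $F$-equivalence approach from control theory, we construct a transformation which maps the perturbed operator to a simpler one, here a normal one. No condition is imposed on the spectrum.
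\end{abstract}

\maketitle

\section{Introduction}

Finding invariant subspaces is the first step in reducing a linear operator to simpler pieces. This step can be carried out for normal operators, by the spectral theorem, for operators commuting with a nonzero compact operator \cite{Lomonosov}, and for subnormal operators \cite{Brown78}. Some structure appears to be needed, since a Hilbert space operator without nontrivial invariant subspaces has recently been announced (see the introduction of \cite{BDKMP}). It is therefore natural to ask which structures still produce invariant subspaces after a perturbation.

In abstract terms, one is given an operator
\begin{equation}\label{eq:T}
T=A+K
\end{equation}
on a Hilbert space, where $A$ belongs to a well understood class and $K$ to an ideal of compact operators, and one looks for a closed invariant subspace of $T$ other than $\{0\}$ and the whole space. For $A$ normal and $K$ of rank one, the question goes back to Halmos and Pearcy in the 1970s. For a long time, positive answers required conditions on the coefficients of $K$ or on the spectral measure of $A$, see \cite{FJKP,FX,PY,GG}. The strongest result we know of is the recent theorem of Guo, Jiang, Wang and Zhu \cite{GJWZ}, which covers $A$ subnormal and $K$ of trace class (see also \cite{roots}).

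The next class is that of hyponormal operators, defined by $A^*A\geq AA^*$. These have no normal extension in general. Brown \cite{Brown87} found invariant subspaces for them when the spectrum is thick, in the sense that rational functions are not dense in $C(\sigma(A))$. Another condition on the spectrum was given by M\"uller and Tomilov \cite{MT}. However, a hyponormal operator which is not normal can have a Jordan arc as its spectrum, and for such operators the results above leave \eqref{eq:T} open even when $K$ has rank one.

Operators of the form \eqref{eq:T} also occur in control theory, as closed-loop operators $\mathcal A+BK$. In the \emph{$F$-equivalence} method one does not study such an operator directly. One constructs a transformation which maps it to a target operator whose behavior is known. Building on \cite{CL,GHXZ}, Hayat and Loko \cite{HL} showed that this can be done without any self-adjointness or skew-adjointness. Their transformation is assembled from resolvent vectors and is normalized on the range of the control operator. It is then analyzed by compactness and duality.

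In this paper we use the idea of mapping to a target operator for the invariant subspace problem, with a normal operator as the target. We prove that \eqref{eq:T} has a nontrivial invariant subspace whenever $A$ is hyponormal and not normal, and $K$ is Hilbert--Schmidt. Outside the normal case, this improves \cite{GJWZ} both in the class of $A$ and in the ideal containing $K$. In fact the self-commutator of $A$ need not have a sign: it is enough that it be of trace class with nonzero trace. The comparison with earlier conditions is made in Section \ref{sec:link}.

\section{Notation and assumptions}

\noindent\textbf{Notation}\;\; Hilbert spaces are complex and separable, and $H$ is infinite-dimensional. Operators are bounded, and $x\otimes y=\langle\cdot,y\rangle x$. We write $\cS_1$ and $\cS_2$ for the trace and Hilbert--Schmidt classes, $\|\cdot\|_1$ and $\|\cdot\|_2$ for their norms, and $[A,B]=AB-BA$. Area measure on $\C$ is $d^2z$, and $\partial=\partial/\partial z$, $\db=\partial/\partial\bar z$.

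An operator is \emph{intransitive} if it has a closed invariant subspace other than $\{0\}$ and the whole space. It is \emph{finitely cyclic} if the orbits of finitely many vectors span a dense subspace. An operator $A$ is \emph{hyponormal} if $[A^*,A]\geq0$, and \emph{almost normal} if $[A^*,A]\in\cS_1$. We recall two classical results.

\begin{lem}[Berger--Shaw \cite{BS}]\label{lem:BS}
A finitely cyclic hyponormal operator is almost normal.
\end{lem}

\begin{lem}[Helton--Howe \cite{HH}, Carey--Pincus \cite{CP}]\label{lem:HH}
If $A$ is almost normal, there is a real, integrable, compactly supported function $g_A$, called its principal function, such that for all polynomials $p,q$,
\[
\tr[p(A)^*,q(A)]=\frac1\pi\int_\C\overline{p'}\,q'\,g_A\,d^2z .
\]
\end{lem}

\noindent\textbf{Assumptions}\;\; Our general result is stated under the following condition.
\begin{itemize}
\item[$(A_1)$] There are a polynomial $p$ and a self-adjoint operator $C_1\in\cS_1$ such that
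\[
[p(A)^*,p(A)]\geq C_1\qquad\text{and}\qquad \tr C_1>0 .
\]
\end{itemize}

\section{Main results}

Our main result is the following.

\begin{theorem}\label{th:main}
Let $A$ be a hyponormal operator on $H$ which is not normal. Then $A+K$ is intransitive for every $K\in\cS_2$.
\end{theorem}

A nonzero positive operator dominates a positive operator of rank one. Hence such an $A$ satisfies $(A_1)$ with $p(z)=z$, and Theorem \ref{th:main} is a particular case of a more general statement.

\begin{theorem}\label{th:general}
Assume that $A$ satisfies $(A_1)$, let $K\in\cS_2$ and set $T=A+K$. Then $T$ is intransitive. Moreover, if $T$ is finitely cyclic, there are a normal operator $N$ and a nonzero compact operator $X$ such that
\begin{equation}\label{eq:opeq}
XT=NX .
\end{equation}
\end{theorem}

\begin{corollary}[Almost normal operators]\label{cor:g}
Let $A$ be almost normal with $g_A\neq0$, which holds in particular if $\tr[A^*,A]\neq0$. Then $A+K$ is intransitive for every $K\in\cS_2$.
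\end{corollary}

\begin{proof}
Suppose that $\tr[p(A)^*,p(A)]=0$ for every $p$. By polarization and Lemma \ref{lem:HH}, all the moments $\int\bar z^jz^lg_A\,d^2z$ vanish, so $g_A=0$. Hence this trace is nonzero for some $p$. According to its sign, $A$ or $A^*$ satisfies $(A_1)$. An operator is intransitive if and only if its adjoint is.
\end{proof}

\begin{corollary}[Trace class perturbations]\label{cor:S1}
If $A$ is any hyponormal operator on $H$ and $K\in\cS_1$, then $A+K$ is intransitive.
\end{corollary}

\begin{proof}
If $A$ is not normal, apply Theorem \ref{th:main}. If $A$ is normal, apply the theorem of \cite{GJWZ}: the sum of a subnormal operator and a trace class operator is intransitive.
\end{proof}

\begin{rmk}
The normal case of Corollary \ref{cor:S1} is the only place where an earlier invariant subspace theorem is used. Hilbert--Schmidt perturbations of normal operators are not covered by our results.
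\end{rmk}

\subsection{Link with the Fredholm index and existing conditions}\label{sec:link}

If $A-z$ is Fredholm with nonzero index, then for every compact $K$, either $A+K$ or its adjoint has an eigenvector. Off the essential spectrum, $g_A(z)$ is minus the index of $A-z$, see \cite{HH}. Corollary \ref{cor:g} thus extends the index criterion to the case where $g_A$ lives on the essential spectrum itself, at the price of replacing compact perturbations by Hilbert--Schmidt ones.

This case does occur. Let $\Gamma$ be a Jordan arc all of whose subarcs have positive area. There is a hyponormal operator $A$ with spectrum $\Gamma$ and self-commutator of rank one \cite{MP}. All its Fredholm indices vanish, and \cite{Brown87} does not apply because polynomials are dense in $C(\Gamma)$. Moreover, for $K\in\cS_1$, the operator $T=A+K$ is not of the form treated in \cite{GJWZ}. Indeed, a subnormal operator with essential spectrum $\Gamma$ is normal, whereas $\tr[T^*,T]=\tr[A^*,A]>0$.

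\subsection{Application to singular integral operators}

Let $a,b\in L^\infty(0,1)$ be real-valued with $a\neq0$, and let $\kappa\in L^2((0,1)^2)$.

\begin{corollary}
The following operator on $L^2(0,1)$ is intransitive:
\[
Tf(x)=(x+ib(x))f(x)+\frac{a(x)}{\pi}\,\mathrm{p.v.}\!\int_0^1\frac{a(t)f(t)}{x-t}\,dt+\int_0^1\kappa(x,t)f(t)\,dt .
\]
\end{corollary}

\begin{proof}
The last term is Hilbert--Schmidt. The sum $A$ of the first two terms satisfies $[A^*,A]=\frac2\pi\,a\otimes a$, so Theorem \ref{th:main} applies.
\end{proof}

\subsection{Application to Toeplitz operators}

\begin{corollary}
Let $\phi=\sum_{n\in\mathbb Z}c_ne^{in\theta}$ be bounded, with $\sum|n||c_n|^2<\infty$ and $\sum n|c_n|^2\neq0$. Then every Hilbert--Schmidt perturbation of the Toeplitz operator $T_\phi$ on the Hardy space $H^2$ is intransitive.
\end{corollary}

\begin{proof}
The Hankel operators $H_\phi$ and $H_{\bar\phi}$ are Hilbert--Schmidt, and $[T_\phi^*,T_\phi]=H_{\bar\phi}^*H_{\bar\phi}-H_\phi^*H_\phi$ has trace $\sum n|c_n|^2$. Apply Corollary \ref{cor:g}.
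\end{proof}

\section{Strategy and outline}

Theorem \ref{th:general} rests on two propositions. The first one provides the transformation.

\begin{prop}\label{prop:transform}
Let $T=A+K$ be finitely cyclic, where $K\in\cS_2$ and $A$ satisfies $(A_1)$ with $p(z)=z$. Then there are a bounded Borel set $E\subset\C$ of positive area and a nonzero compact operator $X:H\to L^2(E,d^2z)$ such that $XT=M_zX$, where $M_z$ is multiplication by $z$.
\end{prop}

The second one brings an invariant subspace back from the target. It requires no other assumption on $T$.

\begin{prop}\label{prop:back}
Let $T$ be any operator on $H$. If \eqref{eq:opeq} holds with $N$ normal and $X$ compact and nonzero, then $T$ is intransitive.
\end{prop}

\noindent\textbf{Principle of the approach.} In \cite{HL} the transformation is an isomorphism. Here $T$ need not be similar to a normal operator, so we give up invertibility and ask for compactness instead. The idea of mapping to a simple target is as in \cite{HL}, but the construction has to be different, since there is no basis of eigenvectors.

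We first map $T$ to a hyponormal operator $S$. The condition on the transformation $Z$ is nonlinear, but it becomes linear in $Z^*Z$ and can then be solved by duality. Next, with $D=[S^*,S]^{1/2}$, we consider the regularized resolvent vectors
\[
v_\eps(z)=\big((S-z)^*(S-z)+\eps\big)^{-1}D\,\ell(z),
\]
and we try to set $Xx(z)=\lim_{\eps\to0}\langle x,v_\eps(z)\rangle$. The unknown $\ell(z)$ plays the role of the feedback coefficients of \cite{HL}. It is selected by the normalization $Dv_\eps(z)\to\ell(z)$, which is the counterpart of their condition $TB=B$. This normalization forces the operator equality. If it holds at a sufficient rate, it also forces the compactness of $X$.

\medskip
\noindent\textbf{Outline of the proof.}
\begin{enumerate}
\item Map $T$ to a hyponormal operator $S$ which is not normal.
\item Derive an elliptic equation for the rate at which the normalization is reached.
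\item Deduce that this rate is positive in some direction, for all $z$ in a set of positive area.
\item Show that $X$ is compact and satisfies the operator equality.
\item Construct a small vector whose transform is close to $1$ on a set of controlled size.
\item Combine many independent copies of this vector.
\item Iterate, to obtain nonzero vectors $x,y$ with $\langle T^nx,y\rangle=0$ for all $n\geq0$.
\end{enumerate}

Several ingredients come from elsewhere. Step 1 uses the first of the Bram--Halmos inequalities \cite{Bram}, and its trace computation is modeled on \cite{BS,Voiculescu}. Local resolvents and generalized eigenvectors of hyponormal operators were studied by Putnam, Radjabalipour, Clancey and Putinar, see \cite{MP}. The function $k$ of Step 2 is a version of the determining function of Carey and Pincus. The identities in Step 2 and in Lemma \ref{lem:L2} were suggested by the theory of instantons and hyperbolic monopoles \cite{Atiyah,CG}. Step 6 uses Maurey's empirical method \cite{Pisier}, and the iteration of Step 7 follows the pattern introduced by Brown \cite{Brown78}.

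\section{Proof of Theorem \ref{th:general}}

\subsection{Step 1: a hyponormal target}

\begin{prop}\label{prop:hypo}
Let $T=A+K$, where $K\in\cS_2$ and $A$ satisfies $(A_1)$ with $p(z)=z$. There are a hyponormal, non-normal operator $S$ on a Hilbert space $\widehat H$ and an operator $Z:H\to\widehat H$ with dense range such that $ZT=SZ$.
\end{prop}

For linear maps $x,u:\C^n\to H$ we set
\[
\mathcal E(x,u)=xx^*+Txu^*+ux^*T^*+Tuu^*T^* .
\]

\begin{lem}\label{lem:trace}
Let $G=(I+uu^*)^{-1}$ and $F=I-G$. Then $F$ is positive, has finite rank, and
\[
\tr\big(G\,\mathcal E(x,u)\big)\geq\tr\big(F[T^*,T]\big)+\|[T,F]\|_2^2 .
\]
\end{lem}

\begin{proof}
Completing the square in $x$ gives
\[
\tr(G\mathcal E(x,u))\geq\tr(u^*T^*GTu)-\tr(u^*GTG^{-1}T^*Gu).
\]
Let $(e_i)$ be an orthonormal basis with $uu^*e_i=\sigma_ie_i$. Put $\gamma_i=(1+\sigma_i)^{-1}$ and $t_{ij}=\langle Te_j,e_i\rangle$. Only finitely many $\sigma_i$ are nonzero, so the sums below converge absolutely. Since $\sigma_i\gamma_i=1-\gamma_i$, the right-hand side equals
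\[
\sum_{i,j}|t_{ij}|^2\Big(\gamma_i\sigma_j-\frac{\sigma_i\gamma_i^2}{\gamma_j}\Big)
=\sum_{i,j}|t_{ij}|^2(\gamma_i-\gamma_j)+\sum_{i,j}|t_{ij}|^2\frac{(\gamma_i-\gamma_j)^2}{\gamma_j}.
\]
The first sum on the right is $\tr(F[T^*,T])$. The second is at least $\|[T,F]\|_2^2$, because $\gamma_j\leq1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hypo}]
Adding a finite rank operator to $A$ changes $[A^*,A]$ by a finite rank operator of trace zero. Moving a finite rank part of $K$ into $A$, we may therefore assume that $\delta:=\tr C_1-\|K\|_2^2>0$. Let $C_0=C_1-[K^*,K]$, so that $\tr C_0=\tr C_1$. Expanding the self-commutator of $A=T-K$ gives
\[
[T^*,T]\geq C_0+[K^*,T]+[K^*,T]^* .
\]
Let $F,G$ be as in Lemma \ref{lem:trace}. We have $\tr(F[K^*,T])=\tr(K^*[T,F])$, and twice the modulus of this number is at most $\|K\|_2^2+\|[T,F]\|_2^2$. Hence
\begin{equation}\label{eq:lower}
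\tr(G\mathcal E(x,u))\geq\tr(FC_0)-\|K\|_2^2\geq\delta-\tr(G|C_0|).
\end{equation}

In the real Banach space of pairs of self-adjoint trace class operators, consider
\[
\mathcal C=\big\{(\mathcal E(x,u)+P_1,\;P_2-uu^*)\;:\;n\geq1,\ x,u:\C^n\to H,\ 0\leq P_1,P_2\in\cS_1\big\}.
\]
This is a convex cone, as one sees by concatenating columns. By dominated convergence we can fix $M>0$ with $\tr\big(|C_0|(\frac12+M|C_0|)^{-1}\big)\leq\delta/2$. We claim that $(0,-M|C_0|)$ is not in the closure of $\mathcal C$. Indeed, if $\|P_2-uu^*+M|C_0|\|_1\leq\frac12$, then $I+uu^*\geq\frac12+M|C_0|$. Thus $G\leq(\frac12+M|C_0|)^{-1}$, and \eqref{eq:lower} gives
\[
\|\mathcal E(x,u)+P_1\|_1\geq\tr(G\mathcal E(x,u))\geq\delta/2 .
\]

By the Hahn--Banach theorem there are bounded self-adjoint operators $Q,Y$ such that the functional $(B_1,B_2)\mapsto\tr(QB_1)+\tr(YB_2)$ is nonnegative on $\mathcal C$ and negative at $(0,-M|C_0|)$. It follows that $Q\geq0$, $Y\geq0$ and $Y\neq0$. With $Z=Q^{1/2}$ and $n=1$ we obtain
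\begin{equation}\label{eq:LMI}
\|Zx\|^2+2\re\langle ZTx,Zu\rangle+\|ZTu\|^2\geq\langle Yu,u\rangle,\qquad\forall x,u\in H .
\end{equation}
Replacing $x$ by its multiples, we get $|\langle ZTx,Zu\rangle|\leq\|Zx\|\|ZTu\|$. Hence the sequence $a_n=\|ZT^nx\|$ satisfies $a_{n+1}^2\leq a_na_{n+2}$. If $a_1\neq0$, then $a_0\neq0$ and $a_n\geq a_0(a_1/a_0)^n$. Since $a_n=O(\|T\|^n)$, we conclude that $a_1\leq\|T\|a_0$ in all cases.

Therefore $SZx:=ZTx$ defines a bounded operator on $\widehat H=\overline{ZH}$. Taking the infimum over $x$ in \eqref{eq:LMI} yields $\|SZu\|^2-\|S^*Zu\|^2\geq\langle Yu,u\rangle$. So $S$ is hyponormal and not normal.
\end{proof}

\subsection{Step 2: an equation for the rate of normalization}

In Steps 2--4, $S$ is a hyponormal operator on $\widehat H$ such that $D=[S^*,S]^{1/2}$ is Hilbert--Schmidt and nonzero. For $z\in\C$ and $\eps>0$ we set
\[
S_z=S-z,\qquad L=S_z^*S_z+\eps,\qquad \tilde L=S_zS_z^*+\eps=L-D^2,\qquad k=I-DL^{-1}D .
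\]
From $\tilde LS_z=S_zL$ we get
\begin{equation}\label{eq:alg}
\tilde L^{-1}S_z=S_zL^{-1},\qquad S_zL^{-1}S_z^*=I-\eps\tilde L^{-1},\qquad S_z^*\tilde L^{-1}S_z=I-\eps L^{-1}.
\end{equation}
We also have $\partial L^{-1}=L^{-1}S_z^*L^{-1}$ and $\db L^{-1}=L^{-1}S_zL^{-1}$. From $L-\tilde L=D^2$ we get $kD\tilde L^{-1}=DL^{-1}$, and then $k^{-1}=I+D\tilde L^{-1}D$. So $k$ is invertible and $0\leq k\leq I$, and $k$ is nondecreasing in $\eps$. Finally $k-k^2=DL^{-1}\tilde LL^{-1}D$. For $\ell\in\widehat H$ and $v=L^{-1}D\ell$, this reads
\begin{equation}\label{eq:energy}
\langle k\ell,\ell\rangle=\|\ell-Dv\|^2+\|S_z^*v\|^2+\eps\|v\|^2 .
\end{equation}
Thus $k$ measures both the error in the normalization and the error in the operator equality. Its logarithmic derivative is
\[
\Theta:=\eps k^{-1}\partial_\eps k=\eps D\tilde L^{-1}L^{-1}D,
\]
a smooth function of $(z,\eps)$ with values in $\cS_1$. We have $k\Theta=\eps DL^{-2}D\neq0$, and $0\leq k\Theta\leq k$ by \eqref{eq:energy}. Hence $\Theta$ is self-adjoint for the inner product $\langle\cdot,\cdot\rangle_k=\langle k\,\cdot,\cdot\rangle$. Its eigenvalues $\theta_i$ lie in $[0,1]$, and the largest one, $\theta_{\max}$, is positive. We put
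\[
\tau_n=\tr\Theta^n,\qquad \cP=\eps\partial_\eps^2+\partial\db .
\]
Note that $\tau_n\leq\tau_1$, that $\theta_{\max}\leq\tau_n^{1/n}\leq\tau_1$, and that
\begin{equation}\label{eq:decay}
\tau_1\leq\eps\|D\|_2^2\,\big((|z|-\|S\|)_+^2+\eps\big)^{-2}.
\end{equation}

\begin{lem}\label{lem:bochner}
One has $\cP\tau_1=0$ and $\int_\C\tau_1\,d^2z=\pi\|D\|_2^2$. For $n\geq2$ one has $\cP\tau_n\geq0$ and $\cP(\tau_n^{1/n})\geq0$. Moreover $\cP\tau_2\geq2\eps\|\partial_\eps\Theta\|_k^2$, where $\|\cdot\|_k$ is the operator norm for $\langle\cdot,\cdot\rangle_k$.
\end{lem}

\begin{proof}
Let $\Psi=DS_zL^{-1}D$ and $\Lambda=k^{-1}\db k$. By \eqref{eq:alg},
\[
\Lambda=-D\tilde L^{-1}S_zL^{-1}D=\partial_\eps\Psi,\qquad
\partial\Psi=D(S_zL^{-1}S_z^*-I)L^{-1}D=-\Theta .
\]
Since $\tr\Psi=-\|D\|_2^2/\bar z+O(|z|^{-2})$ at infinity, Stokes' formula gives the integral of $\tau_1$. We also obtain $\partial\Lambda=-\partial_\eps\Theta$. Next, the equality $\db\partial_\eps k=\partial_\eps\db k$ can be written as
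\[
\Xi:=\db\Theta+[\Lambda,\Theta]=\eps\partial_\eps\Lambda .
\]
Combining the last two relations, we find
\begin{equation}\label{eq:PDE}
\eps\partial_\eps^2\Theta+\partial\Xi=0 .
\end{equation}
Differentiating $k\Theta=\Theta^*k$ with respect to $\bar z$ and $\eps$ gives $k\Xi=(\partial\Theta)^*k$ and $k\,\partial_\eps\Theta=(\partial_\eps\Theta)^*k$. So, for $\langle\cdot,\cdot\rangle_k$, the operator $\Xi$ is the adjoint of $\partial\Theta$, and $\partial_\eps\Theta$ is self-adjoint.

By cyclicity of the trace, $\partial_\eps\tau_n=n\tr(\Theta^{n-1}\partial_\eps\Theta)$ and $\db\tau_n=n\tr(\Theta^{n-1}\Xi)$. We differentiate once more and use \eqref{eq:PDE}. This gives $\cP\tau_1=0$. For $n\geq2$, at a given point, we take matrix entries in a $\langle\cdot,\cdot\rangle_k$-orthonormal eigenbasis of $\Theta$ and get
\[
\cP\tau_n=n\sum_{l=0}^{n-2}\sum_{i,j}\theta_i^{\,l}\,\theta_j^{\,n-2-l}\,\omega_{ij},
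\qquad \omega_{ij}=\eps|(\partial_\eps\Theta)_{ij}|^2+|(\partial\Theta)_{ij}|^2,
\]
with the convention $0^0=1$. This proves $\cP\tau_n\geq0$ and the bound for $\cP\tau_2$. Finally, the Cauchy--Schwarz inequality and the terms $i=j$ above give
\[
\eps|\partial_\eps\tau_n|^2+|\partial\tau_n|^2\leq n^2\tau_n\sum_i\theta_i^{\,n-2}\omega_{ii}\leq\frac n{n-1}\,\tau_n\,\cP\tau_n ,
\]
which is the inequality $\cP(\tau_n^{1/n})\geq0$.
\end{proof}

\subsection{Step 3: a direction in which $k$ decays}

\begin{prop}\label{prop:decay}
For all $z$ in a set of positive area, there are $\ell\neq0$ and $\gamma>0$ such that $\langle k(z,\eps)\ell,\ell\rangle=O(\eps^\gamma)$ as $\eps\to0$.
\end{prop}

\begin{proof}
Let $f$ be smooth, with $0\leq f\leq\tau_1$ and $\cP f\geq0$, and let $V(\eps)=\int f\,d^2z$. This function is continuous by \eqref{eq:decay}, and $0\leq V\leq\pi\|D\|_2^2$. We test $\eps^{-1}\cP f$ against $\chi(z/R)\eta(\eps)$, where $\chi$ is a radially nonincreasing cutoff and $0\leq\eta\in C_c^\infty(0,\infty)$, and we let $R\to\infty$. This shows that $V''=\eps^{-1}\int\cP f\,d^2z$ in the sense of distributions. So $V$ is convex and bounded on $(0,\infty)$, and therefore
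\begin{equation}\label{eq:V}
V\text{ is nonincreasing},\qquad \iint\cP f\,d^2z\,d\eps=\int_0^\infty\eps V''\,d\eps=\int_0^\infty(-V')\,d\eps<\infty .
\end{equation}
We draw three consequences.
\begin{itemize}
\item Take $f=\tau_n^{1/n}$ and let $n\to\infty$. Then $\int\theta_{\max}\,d^2z$ is positive and nonincreasing in $\eps$. By $\theta_{\max}\leq1$, \eqref{eq:decay} and dominated convergence, $\limsup_{\eps\to0}\theta_{\max}>0$ on a set of positive area.
\item Take $f=\tau_2$. For almost every $z$ we have $\int_0^1\eps\|\partial_\eps\Theta\|_k^2\,d\eps<\infty$.
\item Take $f=\tau_n$. Then Lemma \ref{lem:limit} of the Appendix applies to $\tau_1$ and to $\tau_1-\tau_n$. So, for almost every $z$, all the $\tau_n(z,\eps)$ have finite limits as $\eps\to0$.
\end{itemize}

Fix $z$ with these three properties. The measures $\nu_\eps=\sum_i\theta_i\delta_{\theta_i}$ on $[0,1]$ have moments $\tau_1,\tau_2,\dots$, so they converge weakly to a measure $\nu$. For each $c>0$, the number of atoms of $\nu_\eps$ in $[c,1]$ stays bounded, so $\operatorname{supp}\nu\cap(c,1]$ is finite. Also $\nu((0,1])>0$, because $\lim\tau_2\geq\limsup\theta_{\max}^2>0$. We can thus choose $0<a<b<1$ with $\nu([a,b])=0$ and $\nu((b,1])>0$.

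An atom of $\nu_\eps$ in $[a,b]$ has mass at least $a$. Hence, for small $\eps$, the spectrum of $\Theta$ avoids $[a,b]$ and meets $(b,1]$. In the variable $t=-\log\eps$ we have $k'=-k\Theta$ and $\int_0^\infty\|\Theta'\|_k^2\,dt<\infty$. Lemma \ref{lem:ODE} of the Appendix gives the result, with $\gamma=b/2$.
\end{proof}

\subsection{Step 4: $X$ is compact and satisfies the operator equality}

\begin{lem}\label{lem:L2}
For $x\in\widehat H$ and $\eps>0$, one has $\int_\C\eps\|L^{-1}x\|^2\,d^2z\leq\pi\|x\|^2$.
\end{lem}

\begin{proof}
Since $L^{-1}\leq\tilde L^{-1}$, \eqref{eq:alg} shows that $S_zL^{-1}S_z^*$ and $S_z^*L^{-1}S_z$ are both at most $I-\eps L^{-1}$. Hence
\[
\partial\db L^{-1}=L^{-1}\big(S_z^*L^{-1}S_z+S_zL^{-1}S_z^*-I\big)L^{-1}\leq L^{-2}-2\eps L^{-3}=\partial_\eps(\eps L^{-2}).
\]
The left-hand side has integral zero over $\C$, because $\db L^{-1}=O(|z|^{-3})$. So the integral in the statement is nondecreasing in $\eps$. The substitution $z=\sqrt\eps\,\zeta$ shows that, as $\eps\to\infty$, it tends to $\|x\|^2\int(1+|\zeta|^2)^{-2}d^2\zeta=\pi\|x\|^2$.
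\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:transform}]
Let $S$ and $Z$ be given by Proposition \ref{prop:hypo}. Since $Z$ has dense range, $S$ is finitely cyclic. By Lemma \ref{lem:BS}, Steps 2 and 3 apply to $S$.

We first choose $\ell$ measurably. The operators $W_n(z)=\big(I+\sum_{j=1}^nj^4k(z,e^{-j})\big)^{-1}$ decrease strongly to an operator $W(z)$. If $z$ and $\ell$ are as in Proposition \ref{prop:decay}, then $\langle W_n^{-1}\ell,\ell\rangle$ is bounded in $n$. As $\|\ell\|^4\leq\langle W_n\ell,\ell\rangle\langle W_n^{-1}\ell,\ell\rangle$, we get $W(z)\neq0$. By separability, there are a unit vector $\xi$ and a bounded Borel set $E$ of positive area on which the Borel function $\ell(z):=W(z)\xi$ does not vanish. For $j\leq n$,
\[
j^4\langle k(z,e^{-j})W_n\xi,W_n\xi\rangle\leq\langle\xi,W_n\xi\rangle\leq1 .
\]
Letting $n\to\infty$, we obtain $\langle k(z,\eps)\ell(z),\ell(z)\rangle\leq j^{-4}$ for $\eps\leq e^{-j}$. Set $v_\eps(z)=L^{-1}D\ell(z)$. By \eqref{eq:energy},
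\begin{equation}\label{eq:small}
\|\ell-Dv_\eps\|^2+\|S_z^*v_\eps\|^2+\eps\|v_\eps\|^2\leq j^{-4},\qquad z\in E,\ \eps\leq e^{-j}.
\end{equation}

Define $X_\eps:\widehat H\to L^2(E)$ by $X_\eps x(z)=\langle x,v_\eps(z)\rangle$. This operator is Hilbert--Schmidt, since $v_\eps$ is bounded on $E$. We have $\partial_\eps X_\eps x(z)=-\langle L^{-1}x,v_\eps(z)\rangle$. By Lemma \ref{lem:L2} and \eqref{eq:small},
\[
\|\partial_\eps X_\eps x\|_{L^2(E)}\leq\sqrt\pi\,j^{-2}\eps^{-1}\|x\|,\qquad \eps\leq e^{-j}.
\]
Hence $\|X_{e^{-j-1}}-X_{e^{-j}}\|\leq\sqrt\pi\,j^{-2}$, and $X_{e^{-j}}$ converges in operator norm to a compact operator $\widehat X$. Moreover,
\[
(X_\eps S-M_zX_\eps)x(z)=\langle x,S_z^*v_\eps(z)\rangle,\qquad X_\eps Dx(z)=\langle x,Dv_\eps(z)\rangle .
\]
By \eqref{eq:small}, we get $\widehat XS=M_z\widehat X$ and $\widehat XDx(z)=\langle x,\ell(z)\rangle$. In particular $\widehat X\neq0$. Since $Z$ has dense range, $X=\widehat XZ$ has the required properties.
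\end{proof}

\subsection{Step 5: an elementary correction}

We turn to Proposition \ref{prop:back}. In Steps 5 and 6, $\mu$ is a probability measure and $R:H\to L^2(\mu)$ is compact. We assume that $R$ is \emph{nowhere bounded}, meaning that
\begin{equation}\label{eq:NB}
\sup_{\|v\|\leq1}\|Rv\|_{L^\infty(\Delta)}=\infty\qquad\text{whenever }\mu(\Delta)>0 .
\end{equation}
This remains true if $v$ is restricted to a closed subspace $H_1$ of finite codimension. Indeed, one can shrink $\Delta$ so that $R$ maps a basis of $H_1^\perp$ to functions bounded on $\Delta$. By a \emph{density} we mean a bounded function $\kappa\geq0$ with $\int\kappa\,d\mu=1$.

\begin{lem}\label{lem:piece}
There is an absolute constant $c_0\geq1$ with the following property. Let $H_1\subset H$ be closed and of finite codimension, let $\alpha>0$, and let $\mu(\Delta)>\alpha\|R\|^2$. Then there are $u\in H_1$ and a density $\kappa$ vanishing off $\Delta$ such that
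\[
\|u\|^2\leq c_0\alpha,\qquad |1-Ru|\leq\tfrac1{10}\ \text{ on }\{\kappa>0\},\qquad
\int\kappa|Rv|^2d\mu\leq\frac{c_0}\alpha\|v\|^2\quad\forall v\in H_1 .
\]
\end{lem}

\begin{proof}
For a positive trace class operator $\Sigma=\sum s_n\,e_n\otimes e_n$ on $H_1$, with $(e_n)$ orthonormal, let $V_\Sigma=\sum s_n|Re_n|^2$. This function is characterized by $\int wV_\Sigma\,d\mu=\tr(\Sigma R^*wR)$ for $w\in L^\infty(\mu)$. So it depends linearly on $\Sigma$, and $\int V_\Sigma\,d\mu\leq\|R\|^2\tr\Sigma$. On bounded sets, $\Sigma\mapsto V_\Sigma$ is continuous from the weak-$*$ topology to $L^1(\mu)$. This is clear when $R$ has finite rank, and follows in general by approximating $R$ in norm.

Fix a nondecreasing $C^1$ function $\chi$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and set
\[
\mathcal I(\Sigma)=\int_\Delta\chi(V_\Sigma)\,d\mu .
\]
Let $\Sigma_0$ maximize $\mathcal I$ on the weak-$*$ compact set $\{\Sigma\geq0,\ \tr\Sigma\leq\alpha\}$. As $\int V_{\Sigma_0}d\mu<\mu(\Delta)$, the set $\Delta\cap\{V_{\Sigma_0}<1\}$ has positive measure. By \eqref{eq:NB}, there is $e\in H_1$ with $\|e\|^2<\alpha$ such that $|Re|^2\geq2$ on a part of this set of positive measure. Then $\Sigma_1=\Sigma_0+e\otimes e$ satisfies $\tr\Sigma_1<2\alpha$ and $\mathcal I(\Sigma_1)>\mathcal I(\Sigma_0)$.

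For $\beta>0$, the functional $\mathcal I(\Sigma)-\beta/(2\alpha-\tr\Sigma)$, set equal to $-\infty$ when $\tr\Sigma=2\alpha$, is weak-$*$ upper semicontinuous on $\{\Sigma\geq0,\ \tr\Sigma\leq2\alpha\}$. Let $\Sigma$ be a maximizer. We take $\beta$ so small that the value at $\Sigma_1$ exceeds $\mathcal I(\Sigma_0)$. Then $\alpha<\tr\Sigma<2\alpha$. Put
\[
w=\beta^{-1}(2\alpha-\tr\Sigma)^2\,\mathbf 1_\Delta\,\chi'(V_\Sigma).
\]
This function is bounded and nonnegative, and $1\leq V_\Sigma\leq2$ on $\{w>0\}$. The variations $\Sigma+t\,v\otimes v$ with $t\geq0$, and $(1+t)\Sigma$ with $t$ of either sign, give
\begin{equation}\label{eq:KKT}
\int w|Rv|^2d\mu\leq\|v\|^2\quad\forall v\in H_1,\qquad \int wV_\Sigma\,d\mu=\tr\Sigma .
\end{equation}
In particular $\int w\,d\mu\geq\alpha/2$.

Let $u=\sum\sqrt{s_n}\,g_ne_n$, where the $g_n$ are independent standard complex Gaussian variables. Then $\E\|u\|^2<2\alpha$. At almost every point of $\{w>0\}$, the value of $Ru$ is a centered complex Gaussian variable with variance in $[1,2]$. It therefore lies within $\frac1{10}$ of $1$ with probability at least some absolute constant $q\in(0,1)$. Let $B=\{|1-Ru|\leq\frac1{10}\}$ and $\zeta=\int_Bw\,d\mu\big/\int w\,d\mu\in[0,1]$. By Fubini's theorem,
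\[
\E\Big(\zeta-\frac q{4\alpha}\|u\|^2\Big)\geq\frac q2 .
\]
So there is an outcome with $\zeta\geq q/2$ and $\|u\|^2\leq4\alpha/q$. The density $\kappa=w\mathbf 1_B/\int_Bw\,d\mu$ then satisfies $\kappa\leq4w/(q\alpha)$. By \eqref{eq:KKT}, the lemma holds with $c_0=4/q$.
\end{proof}

\subsection{Step 6: averaging the corrections}

\begin{lem}\label{lem:average}
There is an absolute constant $c_1$ such that, for every $a>0$ and every measurable function $\omega$ with $|\omega|\leq1$, there are $u\in H$ and a density $\kappa$ with
\[
\|u\|^2\leq c_1a,\qquad \|R^*(\omega(\kappa-1))\|^2\leq\frac{c_1}a,\qquad \int\kappa\,|1-Ru|\,d\mu\leq\frac12 .
\]
\end{lem}

\begin{proof}
Since $R$ is compact, there is a closed subspace $H_0$ of finite codimension $d$ such that
\begin{equation}\label{eq:H0}
3\,\|R|_{H_0}\|\sqrt{(c_0+1)a}\leq\tfrac1{40}.
\end{equation}
For an integer $J\geq1$, let $\alpha=a/J$ and $\delta=(d+2)\alpha\|R\|^2$. We fix $J$ so large that $\delta\leq\frac12$ and $4\delta\|R\|^2\leq1/a$. Let $\mathcal G$ be the set of pairs $(u,\kappa)$, with $u\in H_0$ and $\kappa$ a density, such that
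\[
\|u\|^2\leq c_0\alpha,\qquad |1-Ru|\leq\tfrac1{10}\ \text{ on }\{\kappa>0\},\qquad
\int\kappa|Rv|^2d\mu\leq\frac{2c_0}\alpha\|v\|^2\quad\forall v\in H .
\]
Let $\mathcal D$ be the set of densities $\rho\leq(1-\delta)^{-1}$. These satisfy $\|\rho-1\|_{L^2}^2\leq2\delta$.

We claim that the convex hull of $\mathcal G$ is at distance zero from $\{0\}\times\mathcal D$ in $H_0\times L^2(\mu;\mathbb R)$. Otherwise there are $e\in H_0$, $\phi\in L^2(\mu;\mathbb R)$ and $s\in\mathbb R$ such that
\begin{equation}\label{eq:sep}
\int\rho\phi\,d\mu<s<\re\langle u,e\rangle+\int\kappa\phi\,d\mu,\qquad\forall\rho\in\mathcal D,\ \forall(u,\kappa)\in\mathcal G .
\end{equation}
Then $\mu(\phi<s)>\delta$, since otherwise the normalized indicator of $\{\phi\geq s\}$ would belong to $\mathcal D$. Let $H_1=H_0\cap e^\perp$ and let $(b_i)$ be an orthonormal basis of $H_1^\perp$. It has at most $d+1$ elements. By Markov's inequality, the set
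\[
\Delta=\{\phi<s\}\cap\Big\{\sum_i|Rb_i|^2\leq1/\alpha\Big\}
\]
has measure greater than $\alpha\|R\|^2$. Let $(u,\kappa)$ be given by Lemma \ref{lem:piece} for $H_1$, $\alpha$ and $\Delta$. Splitting $v$ along $H_1\oplus H_1^\perp$ shows that $(u,\kappa)\in\mathcal G$. But $\langle u,e\rangle=0$ and $\int\kappa\phi\,d\mu<s$, which contradicts \eqref{eq:sep}. This proves the claim.

Consequently there is a random element $(u_1,\kappa_1)$ of $\mathcal G$, taking finitely many values, with
\[
\|\E u_1\|\leq\sqrt a/J,\qquad \|\E\kappa_1-1\|_{L^2}\leq2\sqrt\delta .
\]
Take $J$ independent copies $(u_j,\kappa_j)$ of it, and set $u=\sum_ju_j$ and $\kappa=J^{-1}\sum_j\kappa_j$. By independence,
\[
\E\|u\|^2\leq Jc_0\alpha+a=(c_0+1)a,
\]
and the same bound holds for $u-u_1$. The Cauchy--Schwarz inequality gives $\|R^*(\omega\kappa_j)\|^2\leq2c_0/\alpha$, so that
\[
\E\|R^*(\omega(\kappa-1))\|^2\leq\frac{2c_0}{J\alpha}+4\delta\|R\|^2\leq\frac{2c_0+1}a .
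\]
Finally, $\kappa_1$ is independent of $u-u_1\in H_0$, and $\|\E\kappa_1\|_{L^2}\leq3$. By symmetry and \eqref{eq:H0},
\[
\E\int\kappa|1-Ru|\,d\mu\leq\frac1{10}+\E\int(\E\kappa_1)\,|R(u-u_1)|\,d\mu\leq\frac1{10}+\frac1{40}=\frac18 .
\]
Each of these three random quantities exceeds four times its bound with probability at most $\frac14$. So there is an outcome for which none of them does, and we take $c_1=4(2c_0+1)$.
\end{proof}

\subsection{Step 7: iteration and proof of Proposition \ref{prop:back}}

We compose $X$ with the projection onto a suitable cyclic reducing subspace of $N$. This allows us to assume that $N=M_z$ on $L^2(m)$, where $m$ is a finite measure with compact support. Restricting $m$, we may also assume that $\mathbf 1_\Delta X\neq0$ whenever $m(\Delta)>0$. Suppose, for a contradiction, that $T$ is not intransitive.

The kernel of $\mathbf 1_\Delta X$ is closed and invariant, so it is trivial whenever $m(\Delta)>0$. Thus
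\begin{equation}\label{eq:nonzero}
Xx\neq0\quad m\text{-almost everywhere, for every }x\neq0 .
\end{equation}
Next, $X$ is nowhere bounded. Indeed, suppose that it is bounded into $L^\infty(\Delta)$ with $m(\Delta)>0$. By separability, $Xx(z)=\langle x,\eta(z)\rangle$ almost everywhere on $\Delta$, for some vectors $\eta(z)\in H$. For almost every $z\in\Delta$ we then have $\eta(z)\neq0$ and $T^*\eta(z)=\bar z\eta(z)$. So $\eta(z)^\perp$ is a nontrivial invariant subspace, which is excluded.

For $x\in H$ and $h\in L^2(m)$, let $\mathcal M(x,h)=\int|Xx||h|\,dm$. Put $c_2=1+\sqrt{c_1}$.

\begin{lem}\label{lem:step}
Let $x\neq0$, $h\neq0$ and $\mathcal M=\mathcal M(x,h)$. There are $x'\in H$ and $h'\in L^2(m)$ such that
\[
\mathcal M(x',h')\leq\mathcal M/2,\qquad\|x'-x\|\leq c_2\sqrt{\mathcal M},\qquad\|X^*h'-X^*h\|\leq c_2\sqrt{\mathcal M}.
\]
\end{lem}

\begin{proof}
Let $f=Xx$ and $\tilde h=h\mathbf 1_{\{|h|\leq n|f|\}}$. By \eqref{eq:nonzero} we have $\mathcal M>0$, and we can fix $n$ so large that $\tilde h\neq0$ and $\|X^*(h-\tilde h)\|\leq\sqrt{\mathcal M}$. Set
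\[
a=\mathcal M(x,\tilde h)\in(0,\mathcal M],\qquad d\mu=a^{-1}|f\tilde h|\,dm,\qquad Rv=\frac{Xv}f,\qquad\omega=\frac{\bar f\,\tilde h}{|f\tilde h|}.
\]
Since $\|Rv\|^2_{L^2(\mu)}\leq(n/a)\|Xv\|^2_{L^2(m)}$, the operator $R$ is compact. It is nowhere bounded because $X$ is. Moreover $X^*(\tilde h\phi)=aR^*(\omega\phi)$ for every bounded function $\phi$. Take $u$ and $\kappa$ from Lemma \ref{lem:average}, and let $x'=x-u$ and $h'=\tilde h\kappa$. Then
\[
\mathcal M(x',h')=a\int\kappa|1-Ru|\,d\mu\leq a/2,
\]
and both $\|u\|$ and $\|X^*(h'-\tilde h)\|$ are at most $\sqrt{c_1a}$.
\end{proof}

To start the iteration, let $\mathcal M_0=(8c_2)^{-2}$ and let $e_1,e_2$ be orthonormal. Let $c$ belong to the essential range of $Xe_2/Xe_1$, and put $x_0=e_2-ce_1$. The set $\Delta=\{|Xx_0|\leq\mathcal M_0|Xe_1|\}$ has positive measure. With $h_0=\mathbf 1_\Delta Xe_1/\int_\Delta|Xe_1|^2dm$ we have
\[
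\|x_0\|\geq1,\qquad\|X^*h_0\|\geq\langle e_1,X^*h_0\rangle=1,\qquad\mathcal M(x_0,h_0)\leq\mathcal M_0 .
\]
Since $c_2\sqrt{\mathcal M_0}\sum_{j\geq0}2^{-j/2}<\frac12$, we can apply Lemma \ref{lem:step} indefinitely. We obtain pairs $(x_j,h_j)$ with $\mathcal M(x_j,h_j)\leq2^{-j}\mathcal M_0$, such that $x_j\to x$ and $X^*h_j\to y$ in norm, where $\|x\|,\|y\|\geq\frac12$. For every $n\geq0$,
\[
\langle T^nx,y\rangle=\lim_{j\to\infty}\int z^n\,(Xx_j)\,\overline{h_j}\,dm=0 .
\]
The closed span of the vectors $T^nx$ is therefore a nontrivial invariant subspace. This contradiction proves Proposition \ref{prop:back}.\qed

\subsection{Proof of Theorem \ref{th:general}}

If $T$ is not finitely cyclic, the orbit of any nonzero vector spans a nontrivial invariant subspace. Assume now that $T$ is finitely cyclic. The polynomial $p$ in $(A_1)$ has degree $d\geq1$, because $\tr C_1>0$. The operator $p(T)$ is finitely cyclic, since every polynomial can be written as $\sum_{l<d}q_l(p(w))w^l$. Also $p(T)-p(A)\in\cS_2$. Proposition \ref{prop:transform} thus gives a nonzero compact operator $X_0:H\to L^2(E)$ with $X_0\,p(T)=M_zX_0$.

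For all but finitely many $z\in E$, the polynomial $p-z$ has $d$ simple roots $r_1(z),\dots,r_d(z)$. We choose them as bounded Borel functions of $z$. We write
\[
\frac{p(w)-z}{w-r_i(z)}=\sum_{l=0}^{d-1}c_{i,l}(z)w^l
\qquad\text{and set}\qquad X_i=\sum_{l=0}^{d-1}M_{c_{i,l}}X_0T^l,\quad 1\leq i\leq d .
\]
The coefficients $c_{i,l}$ are bounded, so $X_i$ is compact. Moreover
\[
X_iT-M_{r_i}X_i=X_0\,p(T)-M_zX_0=0 .
\]
By Lagrange interpolation, $X_0x=\sum_iX_ix/p'(r_i)$ almost everywhere, so some $X_i$ is nonzero. This gives \eqref{eq:opeq} with $X=X_i$ and $N=M_{r_i}$. By Proposition \ref{prop:back}, $T$ is intransitive.\qed

\section{Conclusion and perspectives}

We have shown that mapping to a simple target still gives information when the transformation is compact rather than invertible. It produces invariant subspaces for all Hilbert--Schmidt perturbations of non-normal hyponormal operators, and of almost normal operators with nonzero principal function. The following questions are not answered here.
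\begin{itemize}
\item Is every Hilbert--Schmidt perturbation of a normal operator intransitive? The same question arises for almost normal operators with $g_A=0$. In both cases there is no positive trace to use in Step 1.
\item Can $\cS_2$ be replaced by a larger ideal in Theorem \ref{th:main}? The exponent $2$ enters in \eqref{eq:lower}.
\item In Corollary \ref{cor:g}, can the subspace be chosen invariant under every operator commuting with $A+K$?
\end{itemize}

\appendix
\section{Appendix}

\subsection{Boundary limits}

The following is a form of Littlewood's theorem on radial limits, with the classical proof.

\begin{lem}\label{lem:limit}
Let $f\geq0$ be smooth on $\C\times(0,\infty)$, with $\cP f\leq0$ and $\iint|\cP f|\,d^2z\,d\eps<\infty$. Then $f(z,\eps)$ has a finite limit as $\eps\to0$, for almost every $z$.
\end{lem}

\begin{proof}
With $\eps=r^2$, the operator $4r^2\cP=r^2(\partial_r^2+4\partial\db)-r\partial_r$ is the Laplacian of hyperbolic $3$-space. By the Riesz decomposition theorem, $f$ is the sum of a nonnegative harmonic function and a Green potential $U$. The harmonic function has the form $cr^2+\int r^2(|z-\zeta|^2+r^2)^{-2}d\lambda(\zeta)$ with $\lambda$ a positive measure, and it has finite limits almost everywhere by Fatou's theorem. For these facts see \cite{Stoll}.

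It remains to show that $U\to0$ almost everywhere. The Green function is $(\coth\varrho-1)/4\pi$, where $\varrho$ is the hyperbolic distance. For two points $(z,r)$ and $(\zeta,s)$, put $\rho_\pm^2=|z-\zeta|^2+(r\pm s)^2$. Then $\tanh(\varrho/2)=\rho_-/\rho_+$, so
\[
\coth\varrho-1=\frac{(\rho_+-\rho_-)^2}{2\rho_+\rho_-}\leq\frac{8r^2s^2}{\rho_-\rho_+^3}.
\]
The volume element is $s^{-3}d^2\zeta\,ds$. In terms of the finite measure $d\nu=2s\,|\cP f(\zeta,s^2)|\,d^2\zeta\,ds$, we obtain
\[
U(z,r)\leq\frac4\pi\int\frac{r^2}{\rho_-\rho_+^3}\,d\nu(\zeta,s).
\]
Fix $\delta>0$. The region $s\geq\delta$ contributes $O(r^2\delta^{-4})$ as $r\to0$. In the region $s<\delta$ we bound the kernel by $r^{-2}\phi((z-\zeta)/r)$, where $\phi(z)=|z|^{-1}(1+|z|^2)^{-3/2}$ is radial, decreasing and integrable. Hence $\limsup_{r\to0}U(z,r)$ is at most a constant times the Hardy--Littlewood maximal function of the projection of $\nu|_{\{s<\delta\}}$ onto $\C$. Since $\nu(s<\delta)\to0$ as $\delta\to0$, the weak type $(1,1)$ inequality concludes the proof.
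\end{proof}

\subsection{A decaying direction}

The next lemma is a cone argument of the kind used for exponential dichotomies \cite{Coppel}.

\begin{lem}\label{lem:ODE}
Let $k(t)$ and $\Theta(t)$ be $C^1$ operator functions defined for large $t$, with $k$ positive and invertible and $k'=-k\Theta$. Assume that $\Theta$ is compact and self-adjoint for $\langle\cdot,\cdot\rangle_k$, and that its spectrum lies in $[0,a]\cup[b,1]$ and meets $[b,1]$, where $0<a<b$. If $\int^\infty\|\Theta'\|_k^2\,dt<\infty$, there is $\ell\neq0$ with $\langle k(t)\ell,\ell\rangle=O(e^{-bt/2})$.
\end{lem}

\begin{proof}
Let $P(t)$ be the Riesz projection of $\Theta(t)$ associated with $[b,1]$. It is nonzero, of finite rank, and orthogonal for $\langle\cdot,\cdot\rangle_k$. Writing it as an integral over a fixed contour shows that $\eta:=\|P'\|_k\leq C\|\Theta'\|_k$. Let $c=(b-a)/2$, and fix $t_0$ so large that $\int_{t_0}^\infty\eta^2dt<c/2$.

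Let $t_1>t_0$, and choose $\ell$ in the range of $P(t_1)$ with $\langle k(t_0)\ell,\ell\rangle=1$. Set $n=\langle k\ell,\ell\rangle$, $n_+=\langle kP\ell,\ell\rangle$ and $n_-=n-n_+$. Then
\[
n'\leq-bn_+,\qquad n_+'\leq-bn_++\eta n,\qquad n_-'\geq-an_--\eta n .
\]
Hence $\rho=n_-/n$ satisfies $\rho'\geq2c\rho(1-\rho)-\eta$ and $\rho(t_1)=0$. On any interval $[t,t_1]\subset[t_0,t_1]$ where $\rho\leq\frac12$, we have $\rho'\geq c\rho-\eta$, and so
\[
\rho(t)\leq\int_t^{t_1}e^{-c(s-t)}\eta(s)\,ds\leq\Big(\frac1{2c}\int_{t_0}^\infty\eta^2ds\Big)^{1/2}<\frac12 .
\]
By continuity, $\rho<\frac12$ on all of $[t_0,t_1]$. Therefore $n_+(t_0)\geq\frac12$, and $n(t)\leq e^{-b(t-t_0)/2}$ on $[t_0,t_1]$.

Now let $t_1\to\infty$ along a sequence for which the vectors $\ell$ converge weakly. The bound on $n(t)$ passes to the limit by weak lower semicontinuity. The bound $n_+(t_0)\geq\frac12$ passes to the limit because $P(t_0)$ has finite rank, so the limit is nonzero.
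\end{proof}

\end{document}
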